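\documentclass[10pt, a4paper, reqno]{amsart}

\usepackage{amssymb, mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\numberwithin{prop}{section}
\numberwithin{equation}{section}

\newcommand\ddd{\,\mathrm{d}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\Ab{\mathbb{A}}
\newcommand\Kb{\mathbf{K}}
\newcommand\Bb{\mathbf{B}}
\newcommand\Ac{\mathcal{A}}
\newcommand\Cc{\mathcal{C}}
\newcommand\Nc{\mathcal{N}}
\newcommand\Ec{\mathcal{E}}
\newcommand\Lc{\mathcal{L}}
\newcommand\Ds{\mathscr{D}}
\newcommand\pfr{{\mathfrak{p}}}
\newcommand\eps{\epsilon}
\newcommand\Yst{Y^{\mathrm{st}}}
\newcommand\ym{y_{\min}}
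\newcommand\cu{{\mathrm{c}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[A secondary term for quintic del Pezzo surfaces]
{A secondary term in Manin's conjecture for quintic del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\setcounter{tocdepth}{1}

\begin{abstract}
  Outside its lines, the split quintic del Pezzo surface over $\QQ$ has $BP(\log B)+c'B^{4/5}+O(B^{7/9+\eps})$ rational points of symmetric anticanonical height at most $B$, where $P$ is a quartic polynomial and $c'<0$ is explicit. For every smooth quintic del Pezzo surface over every number field, and a large class of heights, we continue the height zeta function to $\Re s>3/4$. This gives such a secondary term for smoothly weighted counts, with error $O(B^{3/4+\eps})$.
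\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth quintic del Pezzo surface over a number field $K$, let $U$ be the complement of its ten lines, and let $H$ be an anticanonical height. For split $X$ over $\QQ$ and the most symmetric choice of $H$, de la Bret\`eche \cite{Bre02} proved Manin's conjecture \cite{FMT89}:
\begin{equation*}
  N_{U,H}(B):=|\{x \in U(K) : H(x) \le B\}| = c_{X,H} B(\log B)^4(1+o(1)),
\end{equation*}
with Peyre's constant $c_{X,H}$ \cite{Pey95}. In this article, we find the true size of the error term. After subtracting $B$ times a polynomial in $\log B$, what remains is asymptotic to a negative multiple of $B^{4/5}$. For smoothly weighted counts, we obtain such an expansion for all $X$ and $K$.

Browning \cite{Bro22} sharpened de la Bret\`eche's error term to $O(B(\log B)^3\log\log B)$, and Bernert and Derenthal \cite{BD25b} gave a short proof of this. They also treated split surfaces over number fields of any degree $d$, for a class of heights that they call admissible, with error term $O(B(\log B)^4(\log\log B)^{-1/(3d+1)})$ \cite{BD25a}. Together with Wilsch \cite{BDW26}, they extended the leading term to all anticanonical heights. For nonsplit surfaces over $\QQ$, there are the asymptotic formulas of de la Bret\`eche and Fouvry \cite{BF04} for one surface, and of Heath-Brown and Loughran \cite{HBL25} for general surfaces with a conic bundle. None of these results identifies a term beyond the leading one.

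\subsection{Height functions}\label{sec:heights}

Let $E$ be an \'etale $K$-algebra of degree $5$. Put $\Sigma=\Hom_K(E,\overline K)=\{1,\dots,5\}$ and $Y=R_{E/K}\PP^1$, so that a geometric point of $Y$ is a tuple $x=(x_1,\dots,x_5)$ of points of $\PP^1$. It is \emph{stable} if no three of the $x_i$ coincide. Let $\Yst$ be the stable locus, and $Y^\circ$ the locus where all $x_i$ are distinct. We represent points of $\PP^1$ by row vectors, with $G=\PGL_2$ acting on the right.

Every $X$ is isomorphic to $\Yst/G$ for some $E$. The map $\Yst\to X$ is a $G$-torsor, and the preimage of $U$ is $Y^\circ$; see \cite[\S 3.1]{Sko01}. The split surface corresponds to $E=K^5$. The Picard rank $r$ of $X$ is the number of fields in the product decomposition of $E$.

For each of the twelve $5$-cycles $C$ in the complete graph on $\Sigma$, let
\begin{equation*}
  m_C(x)=\pm\prod_{ij\in C}\det(x_i,x_j).
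\end{equation*}
These span the space of anticanonical sections over $\overline K$. An adelic metric on $\omega_X^{-1}$ amounts to continuous positive functions $H_v$ on the vectors in $E_v^2$ representing stable points, where $E_v=E\otimes_K K_v$, such that
\begin{equation}\label{eq:homogeneity}
  H_v(\lambda xg)=|N_{E_v/K_v}\lambda|_v^2\,|\det g|_v^5\,H_v(x)\qquad(\lambda\in E_v^\times,\ g\in\GL_2(K_v))
\end{equation}
and $H_v=\max_C|m_C|_v$ for almost all $v$. The height is $H=\prod_vH_v$. We always assume that $H_v$ is locally constant for finite $v$.

We call $H$ \emph{regular} if $H_v$ is smooth for complex $v$, and locally a maximum of finitely many smooth functions for real $v$. The \emph{symmetric height} is given by $H_v=\max_C|m_C|_v$ for all $v$.

\begin{remark*}
  All smooth adelic metrics are regular. So are the admissible heights of \cite{BD25a} if $K$ is totally real; in general, they become regular when the maximum norm is replaced by the Euclidean norm at the complex places. Taking $x=(Y_1,Y_2,Y_3,0,\infty)$ shows that the symmetric height on the split surface is the one defined by the twelve cubics $P_\sigma,Q_\sigma$ in \cite[\S 1.1]{BD25a}. It is the height used in \cite{Bre02,Bro22,BD25b}.
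\end{remark*}

\subsection{The main results}

\begin{theorem}\label{thm:sharp}
  Let $X$ be split over $\QQ$, and let $H$ be the symmetric height. There is a polynomial $P$ of degree $4$ with leading coefficient $c_{X,H}$ such that
  \begin{equation*}
    N_{U,H}(B)=BP(\log B)+c'_{X,H}B^{\frac45}+O\big(B^{\frac79+\eps}\big)
  \end{equation*}
  for $B\ge1$ and $\eps>0$. Here
  \begin{equation*}
    c'_{X,H}=\frac{V_\infty}{2}\,\zeta\Big(\frac35\Big)^5\prod_p\omega'_p<0,
  \end{equation*}
  where, with $u_5=0$,
  \begin{align*}
    V_\infty&=\vol\Big\{(u_1,\dots,u_4)\in\RR^4:\max_C\prod_{ij\in C}|u_i-u_j|\le1\Big\},\\
    \omega'_p&=\sum_{k=0}^2\binom5k\Big(\frac{p-1}{p^{8/5}}\Big)^k\Big(1-\frac1{p^{3/5}}\Big)^{5-k}\pi_{5-k}(p),
  \end{align*}
  and
  \begin{equation*}
    \pi_3(p)=1-\frac1{p^2},\quad \pi_4(p)=1-\frac4{p^2}+\frac3{p^3},\quad \pi_5(p)=1-\frac{10}{p^2}+\frac{15}{p^3}-\frac6{p^4}.
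  \end{equation*}
\end{theorem}

Let $\zeta_E$ be the product of the Dedekind zeta functions of the factors of $E$.

\begin{theorem}\label{thm:zeta}
  Let $X$ be any smooth quintic del Pezzo surface over a number field $K$, and let $H$ be regular. Then
  \begin{equation*}
    Z(s)=\sum_{x\in U(K)}H(x)^{-s}
  \end{equation*}
  continues meromorphically to $\Re s>3/4$, with polynomial growth in vertical strips. Its only singularities there are a pole of order $r$ at $s=1$, with leading coefficient $(r-1)!\,c_{X,H}$, and at most a simple pole at $s=4/5$. The residue of the latter is $\frac45c'_{X,H}$, where $c'_{X,H}$ is the positive multiple of $\zeta_E(3/5)$ given in Lemma~\ref{lem:secondary}.

  In particular, for $w\in C_c^\infty([0,\infty))$ with Mellin transform $\widetilde w$, we have
  \begin{equation*}
    \sum_{x\in U(K)}w\Big(\frac{H(x)}B\Big)=BP_w(\log B)+\frac45\,\widetilde w\Big(\frac45\Big)c'_{X,H}B^{\frac45}+O\big(B^{\frac34+\eps}\big),
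  \end{equation*}
  with a polynomial $P_w$ of degree at most $r-1$.
\end{theorem}

The first assertion of the next statement is a routine consequence. It covers all cases of the main theorem of \cite{BD25a}.

\begin{cor*}
  Let $X,K$ be arbitrary, and let $H_v$ be locally Lipschitz for $v\mid\infty$. Then $N_{U,H}(B)=BP(\log B)+O(B^{1-\delta})$ for some $\delta>0$ and a polynomial $P$ of degree $r-1$ with leading coefficient $c_{X,H}$. If $H$ is regular and $\zeta_E(3/5)\ne0$, then the error term is not $o(B^{4/5})$.
\end{cor*}

\begin{remark*}
  It is natural to expect a formula as in Theorem~\ref{thm:sharp} for all number fields and all admissible heights. We do not prove this. Outside the setting of Theorem~\ref{thm:sharp}, we isolate the secondary term only for weighted counts, and we do not isolate it for maximum norms at complex places. We do not claim that the exponents $7/9$ and $3/4$ are optimal.
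\end{remark*}

\subsection{Overview of the proof}

In place of the universal torsor, we use the torsor $\Yst\to X$. The height zeta function of $\PP^1$ is an Eisenstein series \cite{FMT89}. Hence $Z(s)$ is, up to a sieve, the integral over $G(K)\backslash G(\Ab_K)$ of a product of five Eisenstein series from which the terms with $x_i=x_j$ have been removed.

At height $y$ in the cusp, each factor is close to a combination of $y^s$ and $y^{1-s}$. Since the $x_i$ are distinct, at most one factor contributes $y^s$. This leaves $y^{5-5s}$ and $y^{4-3s}$, whose integrals against $\mathrm dy/y^2$ have poles at $s=4/5$ and $s=1$. The treatment of these terms follows Zagier's regularization \cite{Zag81}. The secondary term for cubic fields \cite{BST13} has a similar origin in a cusp.

The first difficulty is the sieve, which imposes stable reduction at all primes. It moves the five factors to different points, which may lie in different cusps. We arrange that only two of the five factors move at each prime. This step is related to the rescaling arguments in \cite[\S 5]{Bre02} and \cite[\S 5.2]{BD25a}. Rankin's trick then gives convergence for $\Re s>3/4$.

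The second difficulty is the sharp cutoff, for which we need cancellation in all five variables simultaneously. On each component of $U(\RR)$, the symmetric height is a single $|m_C|$. The relevant integral is therefore the trace of a product of five oscillatory operators, and we bound it by an inequality of Kato--Seiler--Simon type \cite[Theorem~4.1]{Sim05}.

\subsection{Plan of the article}

Section~\ref{sec:conjecture} discusses Peyre's constant. In Section~\ref{sec:parameterization}, we derive the integral representation of $Z(s)$. Theorem~\ref{thm:zeta} is proved in Section~\ref{sec:main}. Theorem~\ref{thm:sharp} and the Corollary are proved in Section~\ref{sec:sharp}.

\subsection{Notation and conventions}

We write $s=\sigma+it$ and $\tau=|t|+2$. Implied constants may depend on $X$, $H$, the weight $w$, the small number $\eps>0$, and fixed exponents.

For a place $w$ of a number field $F$, let $|\cdot|_w$ be the normalized absolute value. Let $\|(a,b)\|_w$ be $\max\{|a|_w,|b|_w\}$ for finite $w$, and $(|a|^2+|b|^2)^{[F_w:\RR]/2}$ for $w\mid\infty$. On $E_v^2$, let $\|\cdot\|_v=\prod_{w\mid v}\|\cdot\|_w$. We identify $u\in F$ with $(u,1)\in\PP^1(F)$, and put $\infty=(1,0)$. The measure on $\Ab_F$ gives $\Ab_F/F$ volume $1$.

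Let $S$ consist of the archimedean places of $K$, the primes below those that ramify in $E/\QQ$, and the primes with $H_v\ne\max_C|m_C|_v$. The letter $\pfr$ denotes a prime outside $S$, and $q$ is its norm. We fix embeddings $\overline K\to\overline K_\pfr$, so that the Frobenius at $\pfr$ acts on $\Sigma$; its orbits are the primes of $E$ above $\pfr$.

We equip $[G]=G(K)\backslash G(\Ab_K)$ with the Tamagawa measure, of volume $2$. Let $\Kb=\prod_v\Kb_v$ be the standard maximal compact subgroup, with probability measure $\mathrm dk$. We factor the measures on $G(\Ab_K)$ and $\Ab_E$ so that $\Kb_\pfr$ and the ring of integers of $E_\pfr$ have volume $1$ for all $\pfr \notin S$.

\section{The Manin--Peyre conjecture}\label{sec:conjecture}

Peyre's constant is $c_{X,H}=\alpha(X)\beta(X)\tau_H(X)$. Since $X$ is $K$-rational, we have $\beta(X)=1$, and $\tau_H(X)$ is the Tamagawa volume of $X(\Ab_K)$. The classes of the five conic bundles identify $\Pic(X_{\overline K})\otimes\QQ$ with $\QQ^\Sigma$. Hence the convergence factors in $\tau_H(X)$ come from $\zeta_E$.

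\begin{lemma}\label{lem:alpha}
  If $r_0$ is the number of factors of $E$ that equal $K$, then
  \begin{equation*}
    (r-1)!\,\alpha(X)=2^{1-r}\Big(1+\frac{r_0}3\Big).
  \end{equation*}
\end{lemma}

\begin{proof}
  Suppose that the factors of $E$ have degrees $(1,1,1,1,1)$, $(1,1,1,2)$, $(1,1,3)$, $(1,2,2)$, or $(1,4)$. Then $\alpha(X)$ is $\frac1{144}$, $\frac1{24}$, $\frac5{24}$, $\frac16$, or $\frac23$, respectively, by \cite[Table~8]{DJT08}; see also \cite[\S 2.2]{HBL25}.

  In the case $(2,3)$, one line $D$ is rational. Let $D'$ be the sum of the three conjugate lines meeting it. Then $D^2=-1$, $D'^2=-3$, and $DD'=3$. The discriminant $-6$ is squarefree, so $D,D'$ form a basis of $\Pic X$. They generate the effective cone, and $-K_X=2D+D'$, so $\alpha(X)=\frac12$. If $E$ is a field, then $-K_X$ generates $\Pic X$, and $\alpha(X)=1$. All seven values agree with the formula.
\end{proof}

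\section{Parameterization and M\"obius inversion}\label{sec:parameterization}

\subsection{Heights on the projective line}

For a number field $F$, a point $x\in\PP^1(F)$, and $g\in G(\Ab_F)$, let
\begin{equation*}
  y_F(x,g)=\prod_w\frac{|\det g_w|_w}{\|xg_w\|_w^2},\qquad y_F(g)=\max_{x\in\PP^1(F)}y_F(x,g).
\end{equation*}
Minkowski's theorem gives $y_F(g)\gg1$. Put $\dist_w(x,x')=|\det(x,x')|_w/(\|x\|_w\|x'\|_w)$, which is at most $1$. For $x\ne x'$, the product formula shows that
\begin{equation}\label{eq:repulsion}
  y_F(x,g)\,y_F(x',g)=\prod_w\dist_w(xg_w,x'g_w)^2\le1.
\end{equation}
In particular, the next lemma applies to $W=y_F(\cdot,g)$.

\begin{lemma}\label{lem:gap}
  Let $W:\PP^1(F)\to\RR_{>0}$ satisfy $W(x)W(x')\le\prod_{w\mid\infty}\dist_w(xg_w,x'g_w)^2$ for all $x\ne x'$. For $b>1$ and $y\gg1$, we have
  \begin{equation*}
    \sum_{W(x)\le1/y}W(x)^b\ll y^{1-b}.
  \end{equation*}
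\end{lemma}

\begin{proof}
  For $V\gg1$, cut $\prod_{w\mid\infty}\PP^1(F_w)$ into $O(V)$ cells on which $\prod_{w\mid\infty}\dist_w<1/V$. Each cell contains $xg$ for at most one $x$ with $W(x)\ge1/V$. Now sum over dyadic $V\ge y$.
\end{proof}

The stabilizer $\Bb\subset G$ of $\infty$ consists of the maps $b:u\mapsto au+n$, and $y_K(\infty,b)=|a|^{-1}$. Suppose that $f(bk)$ depends on $b\in\Bb(\Ab_K)$ only through $y=|a|^{-1}$. Then the Iwasawa decomposition gives
\begin{equation}\label{eq:iwasawa}
  \int_{\Bb(K)\backslash G(\Ab_K)}f(g)\ddd g=\kappa\int_\Kb\int_0^\infty f(bk)\,\frac{\mathrm dy}{y^2}\ddd k,
\end{equation}
with a constant $\kappa>0$. By \eqref{eq:repulsion}, the subset of $[G]$ where $y_K(g)>y$ has volume $\kappa/y$ for $y\ge1$. Hence
\begin{equation}\label{eq:integrable}
  \int_{[G]}y_K(g)^{1-\eps}\ddd g<\infty.
\end{equation}

For $i\in\Sigma$, let $E_i=i(E)$. Elements $x\in Y(K)$ and $h\in G(\Ab_E)$ have components $x_i$ and $h_i$ over $E_i$. We put
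\begin{equation*}
  y_i(x,h)=y_{E_i}(x_i,h_i)^{1/[E_i:K]},\qquad y(x,h)=\prod_{i\in\Sigma}y_i(x,h).
\end{equation*}
Note that $y_i(x,h)$ depends only on the Galois orbit of $i$.

\subsection{Local representatives}

We have $U(K)=Y^\circ(K)/G(K)$. Indeed, the fiber of $\Yst\to X$ over a rational point defines a conic with a point over $E$. This conic is split because $E$ has a factor of odd degree.

For $l\in\PP^1(\FF_q)$, let $\gamma_l$ be an integral matrix over $K_\pfr$ whose determinant is a uniformizer and which satisfies $l\gamma_l\equiv0$. The cosets $\gamma_l\Kb_\pfr$ are the neighbors of $\Kb_\pfr$ in the Bruhat--Tits tree $G(K_\pfr)/\Kb_\pfr$. For a Frobenius-stable $J\subset\Sigma$, let $\gamma_l^J\in G(E_\pfr)$ be $\gamma_l$ at the primes in $J$, and $1$ at the others. Then
\begin{equation}\label{eq:neighbor}
  \frac{|N\det\gamma_l^J|_\pfr}{\|x\gamma_l^J\|_\pfr^2}=\frac1{\|x\|_\pfr^2}\prod_{i\in J}q^{\pm1},
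\end{equation}
with the plus sign exactly when $x_i$ reduces to $l$.

\begin{lemma}\label{lem:rho}
  For every $v$, there is a smooth compactly supported function $\rho_v\ge0$ on $\Yst(K_v)$ with $\int_{G(K_v)}\rho_v(xg)\ddd g=1$ for all $x$. For $\pfr\notin S$, we may take the indicator function of the points with stable reduction, and $H_\pfr(x)=\|x\|_\pfr^2$ at such points.
\end{lemma}

\begin{proof}
  The first claim follows from a partition of unity, since $\Yst(K_v)\to X(K_v)$ is a principal bundle over a compact base.

  For $\pfr\notin S$, the function $|\det g|_\pfr^5\|xg\|_\pfr^{-2}$ of $g$ takes values in $q^\ZZ$ and is at most $H_\pfr(x)^{-1}$, so it attains a maximum. If $k\ge3$ of the points $x_ig$ have the same reduction $l$, then $l$ is fixed by Frobenius, and passing to $g\gamma_l$ multiplies the function by $q^{2k-5}>1$. Hence $xg$ has stable reduction at a maximum.

  If $x$ has stable reduction, then a diagonal element outside $\Kb_\pfr$ makes at least three of its points collide. By the Cartan decomposition, the coset $g\Kb_\pfr$ is therefore unique. Finally, at most two disjoint pairs collide in a stable reduction, and some $5$-cycle avoids both.
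\end{proof}

On $\prod_{v\in S}Y(K_v)$, we define
\begin{equation*}
  \Phi_s(x)=\prod_{v\in S}\rho_v(x_v)\Big(\frac{H_v(x_v)}{\|x_v\|_v^2}\Big)^{-s}.
\end{equation*}
For $x\in Y^\circ(K)$, Lemma~\ref{lem:rho} and \eqref{eq:homogeneity} give
\begin{equation}\label{eq:orbit}
  H(x)^{-s}=\int_{G(\Ab_K)}\Phi_s(xg)\,y(x,g)^s\prod_{\pfr\notin S}\rho_\pfr(xg)\ddd g.
\end{equation}

\subsection{M\"obius inversion}

Next, we remove the factors $\rho_\pfr$. Consider the locally constant functions $f$ on the vectors in $E_\pfr^2$ representing points of $Y$ that satisfy $f(\lambda x)=|N\lambda|_\pfr^{-2s}f(x)$. On this space, $G(E_\pfr)$ acts by $(hf)(x)=|N\det h|_\pfr^sf(xh)$. Let $f_0=\|\cdot\|_\pfr^{-2s}$.

\begin{lemma}\label{lem:moebius}
  For $\sigma>0$, every $G(K_\pfr)$-invariant linear form $\Lc$ on this space satisfies
  \begin{equation*}
    \Lc(\rho_\pfr f_0)=\alpha_\pfr\Lc(f_0)+\sum_{|J|=2}\ \sum_{l\in\PP^1(\FF_q)}\beta_{\pfr,J}\,\Lc(\gamma_l^Jf_0),
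  \end{equation*}
  where $J$ runs through the Frobenius-stable pairs. The coefficients are independent of $\Lc$. With $z=q^{-s}$, they have the form
  \begin{equation*}
    \alpha_\pfr=1+z^3R_1(z)+qz^5R_2(z),\qquad\beta_{\pfr,J}=z^3R_J(z),
  \end{equation*}
  where $R_1,R_2,R_J$ belong to a finite set of functions holomorphic in $|z|<1$.
\end{lemma}

\begin{proof}
  All subsets of $\Sigma$ in this proof are Frobenius-stable. Let $\chi_{I,l}$ be the indicator function of the condition that $x_i$ reduces to $l$ for all $i\in I$. An unstable reduction has exactly one point of multiplicity at least $3$. By inclusion--exclusion, $1-\rho_\pfr$ is therefore an integral linear combination of the sums $\sum_l\chi_{I,l}$ with $|I|\ge3$.

  For a Frobenius orbit $O$, equation \eqref{eq:neighbor} gives
  \begin{equation*}
    \chi_{O,l}=\frac{z^{|O|}(\gamma_l^Of_0)/f_0-z^{2|O|}}{1-z^{2|O|}}.
  \end{equation*}
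  Multiplying over the orbits in $I$, we obtain
  \begin{equation*}
    \rho_\pfr f_0=f_0+\sum_{J\subset\Sigma}t_J(z)\sum_l\gamma_l^Jf_0,
  \end{equation*}
  where $t_J$ vanishes to order at least $\max\{|J|,6-|J|\}$ at $z=0$.

  Some element of $G(K_\pfr)$ exchanges the adjacent vertices $\Kb_\pfr$ and $\gamma_l\Kb_\pfr$. Hence $\Lc(\gamma_l^Jf_0)=\Lc(\gamma_l^{\Sigma\setminus J}f_0)$, and only sets with $|J|=0,1,2$ are needed. Their new coefficients $t_J+t_{\Sigma\setminus J}$ vanish to order at least $5,4,3$, respectively. It remains to note that $\sum_l\gamma_l^Jf_0$ equals $(q+1)f_0$ for $J=\emptyset$, and $(z^{-1}+qz)f_0$ for $|J|=1$.
\end{proof}

Let $\Ds$ be the set of finite products $\gamma=\prod_\pfr\gamma_{l_\pfr}^{J_\pfr}\in G(\Ab_E)$ over distinct primes, with $|J_\pfr|=2$. Let $|\gamma|$ be the product of the norms of these primes. Let $c_\gamma(s)$ be the product of the $\beta_{\pfr,J_\pfr}$ over these primes and of the $\alpha_\pfr$ over all other $\pfr\notin S$. This is a Dirichlet series $\sum_nc_{\gamma,n}n^{-s}$ with
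\begin{equation}\label{eq:c_gamma}
  \sum_n|c_{\gamma,n}|n^{-\sigma}\ll|\gamma|^{-3\sigma+\eps}\qquad(3/4\le\sigma\le2).
\end{equation}

We apply Lemma~\ref{lem:moebius} to the local factors of \eqref{eq:orbit}, that is, to the forms $f\mapsto\int_{G(K_\pfr)}(gf)(x)\ddd g$. These converge for $\sigma>1$, since the integrand is $O_{f,x}(q^{-3n\sigma})$ at distance $n$ in the tree. Summing over $Y^\circ(K)/G(K)$ and folding the integral, we get
\begin{equation}\label{eq:representation}
  Z(s)=\sum_{\gamma\in\Ds}c_\gamma(s)\int_{[G]}\Theta(g\gamma,s)\ddd g,\qquad
  \Theta(h,s)=\sum_{x\in Y^\circ(K)}\Phi_s(xh)\,y(x,h)^s,
\end{equation}
provided that the right-hand side converges absolutely. For $\sigma$ slightly larger than $1$, this will follow from Propositions~\ref{prop:pointwise}--\ref{prop:cusp}, because $\Theta(h,\sigma)$ has nonnegative terms.

\section{Estimation of the main contribution}\label{sec:main}

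\subsection{Eisenstein series}

Let $F$ be one of the fields $E_i$, and let $F_S$ be the product of its completions above $S$. For $h\in G(\Ab_F)$ and $\sigma>1$, we regard the Eisenstein series as the measure
\begin{equation*}
  \Ec(\varphi)=\sum_{x\in\PP^1(F)}\varphi(xh)\,y_F(x,h)^s
\end{equation*}
on $\PP^1(F_S)$. Our test functions have a fixed level at the finite places. After a translation by $G(F)$, the maximum $y=y_F(h)$ is attained at $\infty$. We write $\Ec=\Ac+\Cc+\Nc$, where
\begin{equation}\label{eq:AC}
  \Ac(\varphi)=\varphi(\infty h)\,y_F(\infty,h)^s,\qquad
  \Cc(\varphi)=\int_{\Ab_F}\varphi((u,1)h)\,y_F((u,1),h)^s\ddd u.
\end{equation}
These are the two parts of the constant term. If $h=bk$ is an Iwasawa decomposition, then
\begin{equation}\label{eq:C}
  \Cc(\varphi)=y^{1-s}\frac{\zeta_F^S(2s-1)}{\zeta_F^S(2s)}\int_{F_S}\varphi((u,1)k)\,\|(u,1)\|^{-2s}\ddd u,
\end{equation}
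where $\zeta_F^S$ omits the primes above $S$. Thus $\Cc/\zeta_F(2s-1)$ is a holomorphic family of measures of total variation $O(y^{1-\sigma})$ for $\frac12+\eps\le\sigma\le2$.

For $\lambda=(\lambda_w)_{w\mid\infty}$, let
\begin{equation*}
  |\lambda|=\prod_w\lambda_w^{[F_w:\RR]},\qquad\|\varphi\|_\lambda=\Big\|\prod_w(1+\lambda_w^{-2}\Delta_w)^4\varphi\Big\|_2,
\end{equation*}
where $\Delta_w\ge0$ is the Laplacian of the circle or sphere $\PP^1(F_w)$.

\begin{lemma}\label{lem:nonconstant}
  The distribution $\Nc$ is holomorphic for $\sigma>\frac12$. If $\frac12+\eps\le\sigma\le2$, $\frac12<\nu\le3$, and all $\lambda_w\ge\tau$, then
  \begin{equation*}
    \Nc(\varphi)\ll y^{1-\sigma}\Big(\frac{|\lambda|}y\Big)^\nu\|\varphi\|_\lambda.
  \end{equation*}
\end{lemma}

\begin{proof}
  Write $b:u\mapsto au+n$. Multiplying $a$ by an element of $F^\times$, we may assume that its finite part lies in a fixed compact set and that its archimedean components have size $\asymp y^{-1/[F:\QQ]}$. Let $\psi(u)=\varphi((u,1)k)\prod_w\|(u_w,1)\|_w^{-2s}$. By Poisson summation,
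  \begin{equation*}
    \Nc(\varphi)=y^{1-s}\sum_{m\in F^\times}\mathbf e(mn/a)\,\widehat\psi(m/a),
  \end{equation*}
  with the standard additive character $\mathbf e$. At a prime $w$ of norm $q_w$ not above $S$, the local Fourier transform at $m$ is $(1-q_w^{-2s})\sum_{0\le j\le w(m)}q_w^{j(1-2s)}$. Hence the finite places restrict $m$ to a fixed fractional ideal and contribute $O(|Nm|^{\nu-1/2})$. We may thus replace $\psi$ by its archimedean part and estimate $\sum_{m\ne0}|Nm|^{\nu-1/2}|\widehat\psi(m/a)|$.

  A smooth dyadic partition of unity gives $\psi=\sum_R\psi_R$, where $R=(R_w)_{w\mid\infty}$ and $1+|u_w|\asymp R_w$ on the support of $\psi_R$. The invariant measure on $\PP^1(F_w)$ is $\|(u,1)\|_w^{-2}\mathrm du$. As $\sigma\ge\frac12$ and $\lambda_w\ge\tau$, derivatives of order $j_w\le8$ at each place $w$ therefore satisfy
  \begin{equation*}
    \|\partial^j\psi_R\|_2\ll\|\varphi\|_\lambda\prod_w(\lambda_w/R_w)^{j_w}.
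  \end{equation*}
  Let $W(m)=\prod_w(1+|m_w/a_w|R_w/\lambda_w)^8$. The points $m/a$ are $\gg1$ apart, so the large sieve inequality gives
  \begin{equation*}
    \sum_mW(m)^2|\widehat\psi_R(m/a)|^2\ll|R|\,\|\varphi\|_\lambda^2.
  \end{equation*}
  A product of intervals and discs centered at $0$, of total volume $V$, contains $O(V)$ nonzero elements of our ideal, each of norm $O(V)$. A dyadic decomposition thus shows that
  \begin{equation*}
    \sum_{m\ne0}|Nm|^{2\nu-1}W(m)^{-2}\ll\Big(\frac{|\lambda|}{y|R|}\Big)^{2\nu}.
  \end{equation*}
  We conclude by Cauchy--Schwarz, since $\sum_R|R|^{1/2-\nu}$ converges.
\end{proof}

\subsection{Removing the diagonals}

From here, $h=g\gamma$ with $g\in G(\Ab_K)$ and $\gamma\in\Ds$. Choose $\xi\in Y(K)$ maximizing all $y_i(\cdot,h)$. Put $y_i=y_i(\xi,h)\gg1$ and $\ym=\min_iy_i$. The relation $\xi_i=\xi_j$ defines a Galois-stable partition $\pi(h)$ of $\Sigma$ into \emph{blocks}. For $J\subset\Sigma$, let
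\begin{equation*}
  m_{J,\sigma}=\prod_{i\in J}y_i^\sigma\prod_{i\notin J}y_i^{1-\sigma}.
\end{equation*}
Let $M_{\sigma,c}(h)$ be the maximum of $m_{J,\sigma}$ over the sets $J$ that meet each block in exactly one element, multiplied by $\ym^{-c}$ if there is only one block.

We call $h$ \emph{cuspidal} if there is only one block and $\ym>1$. In that case, we put
\begin{equation*}
  \Theta^\cu=\Theta_0+\sum_j\Theta_j,\qquad
  \Theta_0=\Big\langle\Phi_s,\bigotimes\Cc\Big\rangle,\qquad
  \Theta_j=\Big\langle\Phi_s,\Ac_j\otimes\bigotimes\Cc\Big\rangle.
\end{equation*}
Here $j$ runs through the $r_0$ Galois-fixed elements of $\Sigma$, and the tensor products run over the (remaining) factors of $E$. For all other $h$, let $\Theta^\cu=0$.

\begin{prop}\label{prop:pointwise}
  The function $(s-1)^r\Theta(h,s)$ is holomorphic for $\sigma>\frac34$. For $\frac34+2\eps\le\sigma\le1+\eps$ and $c=4(1+\eps-\sigma)$, we have
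  \begin{equation*}
    (s-1)^r\big(\Theta(h,s)-\Theta^\cu(h,s)\big)\ll\tau^{O(1)}M_{\sigma,c}(h).
  \end{equation*}
\end{prop}

\begin{proof}
  We sort the points $x\in Y^\circ(K)$ by $J=\{i:x_i=\xi_i\}$. This set is Galois-stable and meets each block of $\pi(h)$ at most once. Fix such a $J$. By M\"obius inversion over the Galois-stable partitions $\pi$ of $\Sigma$, we replace the condition $x\in Y^\circ$ by the condition that $x$ is constant on the parts of $\pi$.

  The resulting sum is the pairing of $\Phi_s$ with a tensor product that has one factor for each Galois orbit of parts of $\pi$. Consider such an orbit, with union $I\subset\Sigma$ and parts of size $m$. Its factor is a sum over $\PP^1(F)$, where $F$ is the field of definition of one part, so that $|I|=m[F:K]$. There are three cases.

  If $I$ meets $J$, there is at most one term. Since $y_i(x,h)\le1/y_i$ for $x_i\ne\xi_i$, its mass is $\ll\prod_{i\in I\cap J}y_i^\sigma\prod_{i\in I\setminus J}y_i^{1-\sigma}$.

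  If $I\cap J=\emptyset$ and $m=1$, the factor is $\Cc+\Nc$.

  If $I\cap J=\emptyset$ and $m\ge2$, put $W(x)=\prod_{i\in I}y_i(x,h)^{1/m}$ and $y_I=\prod_{i\in I}y_i^{1/m}$. All $h_i$ have the same archimedean component, so \eqref{eq:repulsion} shows that $W$ satisfies the hypothesis of Lemma~\ref{lem:gap}. The points that occur have $W(x)\le1/y_I$. For $\sigma\ge\frac12+\eps$, the total variation is therefore
  \begin{equation}\label{eq:diagonal}
    \ll y_I^{1-m\sigma}=y_I^{1-m}\prod_{i\in I}y_i^{1-\sigma}\ll\ym^{-1}\prod_{i\in I}y_i^{1-\sigma}.
  \end{equation}

  Now expand the factors $\Cc+\Nc$, and multiply by $(s-1)^r$. A term without $\Nc$ is $\ll\tau^{O(1)}m_{J,\sigma}$, with an additional factor $\ym^{-1}$ if the third case occurs. We claim that a term in which $k\ge1$ elements of $\Sigma$ belong to factors $\Nc$ is
  \begin{equation}\label{eq:claim}
    \ll\tau^{O(1)}m_{J,\sigma}\,\ym^{-c}.
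  \end{equation}

  To see this, we mollify the $v$-component of $\Phi_s$ in local coordinates at the scales $1/\lambda_v$, for $\lambda_v=1,2,4,\dots$, using an even kernel. Taking successive differences at each $v\mid\infty$ gives $\Phi_s=\sum_\lambda\Phi_{s,\lambda}$. For real $v$, the function $H_v$ is locally the sum of a convex and a smooth function. Hence it is Lipschitz, and its second derivatives are measures. The difference at scale $1/\lambda_v$ is thus $\ll\tau\lambda_v^{-1}$ in $L^\infty$ and $\ll\tau^2\lambda_v^{-2}$ in $L^1$. For complex $v$, it decays faster than any power of $\lambda_v$. With $L=\prod_v\lambda_v^{[K_v:\RR]}$, we obtain
  \begin{equation}\label{eq:LP}
    \|\Phi_{s,\lambda}\|_\infty\ll\tau^{O(1)}L^{-1},\qquad\|\Phi_{s,\lambda}\|_2\ll\tau^{O(1)}L^{-\frac32},
  \end{equation}
  and each derivative at $v$ costs a factor $O(\lambda_v)$.

  On the line $\sigma=1+\eps$, each $\Nc$ is a measure of total variation $O(y^{1-\sigma})$, by Lemma~\ref{lem:gap} and \eqref{eq:C}. So $\Phi_{s,\lambda}$ contributes $\ll\tau^{O(1)}m_{J,\sigma}L^{-1}$.

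  On the line $\sigma=\frac12+\eps$, we use Lemma~\ref{lem:nonconstant} with $\lambda_w=\tau\lambda_v$ for $w\mid v$. Being a bound in a Hilbert norm, it passes to tensor products. For $k\le4$, we take $\nu=(2+\eps)/k$ and the first bound in \eqref{eq:LP}. For $k=5$, we take $\nu=(\frac52+\eps)/5$ and the second bound. In both cases, the contribution is $\ll\tau^{O(1)}m_{J,\sigma}L^{1+\eps}\ym^{-2}$.

  By the Phragm\'en--Lindel\"of principle, the contribution between these lines is
  \begin{equation*}
    \ll\tau^{O(1)}m_{J,\sigma}\,L^{-1+(2+\eps)c/2}\,\ym^{-c}.
  \end{equation*}
  Since $c\le1-4\eps$, we can sum over $\lambda$. This proves \eqref{eq:claim} and the holomorphy.

  If $h$ is not cuspidal, we are done. If $h$ is cuspidal, then $|J|\le1$, and the sum is empty unless the element of $J$, if any, forms a part of $\pi$ by itself. Hence the only terms that gain from neither \eqref{eq:diagonal} nor \eqref{eq:claim} are those in $\Theta^\cu$.
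\end{proof}

\subsection{Summation over the M\"obius variables}

\begin{prop}\label{prop:majorant}
  Let $\frac34<\sigma\le1$ and $c>3(1-\sigma)$. For sufficiently small $\eps>0$,
  \begin{equation*}
    \sum_{\gamma\in\Ds}|\gamma|^{-3\sigma+\eps}\int_{[G]}M_{\sigma,c}(g\gamma)\,(y_1\cdots y_5)^\eps\ddd g<\infty.
  \end{equation*}
\end{prop}

\begin{proof}
  Let $\delta=1-\sigma<\frac14$. We may fix the partition $\pi=\pi(g\gamma)$, the set $J$ in the definition of $M_{\sigma,c}$, and an index $m$ with $y_m=\ym$. As $y_i\gg1$, we may increase the exponents of the $y_i$. We replace them by the following vector $b=(b_i)$, where the element of $J$ is listed first in each block.
  \begin{equation*}
    \begin{array}{c|l}
      \text{block sizes}&b\\\hline
      \text{all}\le2&1\text{ on each singleton, }(\sigma,\delta)\text{ on each pair}\\
      3,1,1&(\sigma,\delta,\delta\mid1+\delta/2\mid1+\delta/2)\\
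      3,2&(\sigma,\delta,\delta\mid1,\delta)\\
      4,1&(\sigma,\delta,\delta,\delta\mid1+2\delta)\\
      5&(\sigma,\delta,\delta,\delta,\delta),\text{ with $3\delta$ subtracted from entry $m$}
    \end{array}
  \end{equation*}
  For a block $Q$, let $b_Q=\sum_{i\in Q}b_i$. In all cases, we have
  \begin{equation}\label{eq:b_blocks}
    0\le b_Q-1\le\sum_{Q'\ne Q}(b_{Q'}-1),
  \end{equation}
  and for $i\ne j$,
  \begin{equation}\label{eq:b_pairs}
    \begin{aligned}
      -\delta\le b_i+b_j&\le1+\delta&&\text{if $i,j$ lie in the same block,}\\
      0\le b_i+b_j\le2+\delta,\quad|b_i-b_j|&\le1+\delta&&\text{otherwise.}
    \end{aligned}
  \end{equation}
  Averaging $b$ over the Galois group preserves these inequalities and the product $\prod y_i^{b_i}$. So we may assume that $b$ is Galois-invariant.

  Let $\xi_0\in\PP^1(K)$ attain $y_0=y_K(g)$. We also fix $Q_0=\{i:\xi_i=\xi_0\}$, which is a block or empty. Let $\eta=10\eps$. Put $b_i'=b_i+\eps$ for $i\in Q_0$, and $b_i'=b_i+2\eta$ for $i\notin Q_0$. If $Q_0=\Sigma$, we use $c>3\delta$ to subtract a further total of $\eta$ from the entries in the orbit of $m$, in equal parts.

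  The integrand is now $\ll\prod_iy_i(\xi,g\gamma)^{b_i'}$. We bound this by the sum of the same expression over all $x\in Y(K)$, in place of $\xi$, that define the partition $\pi$ and satisfy $\{i:x_i=\xi_0\}=Q_0$. For fixed $x$ and $g$, \eqref{eq:neighbor} shows that the sum over $\gamma$ equals
  \begin{equation}\label{eq:euler}
    \prod_iy_i(x,g)^{b_i'}\prod_\pfr\Big(1+q^{-3\sigma+\eps}\sum_{\{i,j\}}\sum_lq^{\pm b_i'\pm b_j'}\Big).
  \end{equation}
  Here $\{i,j\}$ runs through the Frobenius-stable pairs, and the signs record whether $x_ig$ and $x_jg$ reduce to $l$.

  Call $\pfr$ \emph{exceptional} if $x_ig$ and $x_jg$ have the same reduction for some $x_i\ne x_j$. For all but at most two values of $l$, both signs are negative. By \eqref{eq:b_pairs}, the sum over $l$ is $\ll q^{1+\delta+O(\eps)}$ for nonexceptional $\pfr$, so that the Euler factor is $1+O(q^{-2+4\delta+O(\eps)})$. The product of these factors is bounded because $\delta<\frac14$. For exceptional $\pfr$, the sum over $l$ is $\ll q^{2+\delta+O(\eps)}$, and the Euler factor is $O(1)$.

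  We have $y_i(x,g)=y_0\gg1$ for $i\in Q_0$, and $y_i(x,g)\le1/y_0$ for $i\notin Q_0$. By \eqref{eq:repulsion} over a splitting field of $E$, the product of the norms of the exceptional primes is therefore $\ll\prod_{i\notin Q_0}y_i(x,g)^{-A}$ for a constant $A$. By the divisor bound, \eqref{eq:euler} is
  \begin{equation*}
    \ll y_0^{b'_{Q_0}}\prod_{i\notin Q_0}y_i(x,g)^{b_i+\eta}.
  \end{equation*}

  Next, we sum over $x$. For an orbit of blocks $Q\ne Q_0$ with field of definition $F$, Lemma~\ref{lem:gap} gives
  \begin{equation*}
    \sum_{x_Q\in\PP^1(F)\setminus\{\xi_0\}}y_F(x_Q,g)^{b_Q+\eta|Q|}\ll y_0^{[F:K](1-b_Q-\eta|Q|)}.
  \end{equation*}
  By \eqref{eq:b_blocks}, the total exponent of $y_0$ is
  \begin{equation*}
    b'_{Q_0}-\sum_{Q\ne Q_0}(b_Q-1+\eta|Q|)\le1+5\eps-\eta<1.
  \end{equation*}
  Hence the integral over $g$ converges by \eqref{eq:integrable}.
\end{proof}

\subsection{The contribution of the cusp}

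Let $Z^\cu(s)$ be given by \eqref{eq:representation} with $\Theta^\cu$ in place of $\Theta$.

\begin{prop}\label{prop:cusp}
  There is $\eps_0>0$ such that $Z^\cu(s)$ converges absolutely for $1<\sigma\le1+\eps_0$, and
  \begin{equation*}
    Z^\cu(s)=\frac{\zeta_E(2s-1)}{5s-4}F_0(s)+\sum_j\frac{\zeta_E(2s-1)}{(3s-3)\zeta_K(2s-1)}F_j(s),
  \end{equation*}
  where $F_0$ and the $F_j$ are holomorphic and $O(\sup|\Phi_s|)$ for $\frac34+\eps\le\sigma\le1+\eps_0$.
\end{prop}

\begin{proof}
  If $g\gamma$ is cuspidal, then the common value of the $\xi_i$ lies in $\PP^1(K)$, and it is unique by \eqref{eq:repulsion}. Hence we may integrate over the part of $\Bb(K)\backslash G(\Ab_K)$ where $y_i(\infty,g\gamma)>1$ for all $i$. For $g=bk$ as in \eqref{eq:iwasawa}, this means
  \begin{equation*}
    y>y^*:=\max_iy_i(\infty,k\gamma)^{-1}.
  \end{equation*}
  We extend $\Theta_0$ and $\Theta_j$ to all $h$ by the formulas \eqref{eq:AC}. Replacing $k\gamma$ by $bk\gamma$ multiplies them by $y^{5-5s}$ and $y^{4-3s}$, respectively. So their integrals are
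  \begin{equation}\label{eq:cusp_integrals}
    \frac\kappa{5s-4}\int_\Kb\Theta_0(k\gamma,s)(y^*)^{4-5s}\ddd k,\qquad
    \frac\kappa{3s-3}\int_\Kb\Theta_j(k\gamma,s)(y^*)^{3-3s}\ddd k.
  \end{equation}
  Up to a constant, the two integrals over $\Kb$ are bounded by the integrals of $|\Theta_0|$ and $|\Theta_j|$ over the range $y^*<y<2y^*$. There we have $1<\ym<2$. After dividing by the zeta functions in the statement, \eqref{eq:C} therefore bounds the integrands by $O(\sup|\Phi_s|\,M_{\sigma,1}(g\gamma))$. The sum over $\gamma$ converges by \eqref{eq:c_gamma} and Proposition~\ref{prop:majorant}, whose factors with exponent $\eps$ allow $\sigma$ to vary in a neighborhood of any point of $(\frac34,1]$.
\end{proof}

For the same reason, Propositions~\ref{prop:pointwise} and~\ref{prop:majorant} show that
\begin{equation}\label{eq:remainder}
  (s-1)^r(Z(s)-Z^\cu(s))=\sum_\gamma c_\gamma(s)\int_{[G]}(s-1)^r(\Theta-\Theta^\cu)(g\gamma,s)\ddd g
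\end{equation}
converges absolutely and locally uniformly, and is $O(\tau^{O(1)})$, for $\frac34+\eps\le\sigma\le1+\eps_0$ (after decreasing $\eps_0$). In particular, \eqref{eq:representation} is justified.

\subsection{The local densities}

\begin{lemma}\label{lem:leading}
  We have $\lim_{s\to1}(s-1)^rZ(s)=(r-1)!\,c_{X,H}$.
\end{lemma}

\begin{proof}
  In the expansion of $\Theta$ in the proof of Proposition~\ref{prop:pointwise}, only the term with $r$ factors $\Cc$ has a pole of order $r$. By \eqref{eq:C}, the residue of $\Cc$ at $s=1$ is a rotation-invariant measure that does not depend on $h$. So $\theta^*=\lim_{s\to1}(s-1)^r\Theta(h,s)$ is independent of $h$. Hence \eqref{eq:remainder} and the terms $\Theta_0$ together contribute $\vol([G])\,\theta^*\sum_\gamma c_\gamma(1)$.

  At $s=1$, the average of $\Ac_j$ over the points $k\gamma$ with $k\in\Kb$ is the invariant probability measure. The residue of $\Cc$ over $K$ is $\kappa/\vol([G])$ times this measure, by the usual formula for the residue of an Eisenstein series. By \eqref{eq:cusp_integrals}, each $\Theta_j$ thus contributes one third of the previous amount.

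  At $s=1$, the form $f\mapsto\int_{E_\pfr}f(u,1)\ddd u$ is $G(E_\pfr)$-invariant. By Lemma~\ref{lem:moebius}, we get
  \begin{equation*}
    \theta^*\sum_\gamma c_\gamma(1)=\lim_{s\to1}(s-1)^r\zeta_E(2s-1)\cdot\prod_v\frac1{\zeta_{E,v}(1)}\int_{E_v}\frac{\rho_v(u)\ddd u}{H_v(u,1)}.
  \end{equation*}
  Here $\zeta_{E,v}$ is the Euler factor above $v$, taken to be $1$ for $v\mid\infty$. An invariant volume form on $G$ identifies the canonical bundle of $\Yst$ with the pullback of $\omega_X$. Hence $\mathrm du/H_v(u,1)$ is the product of Peyre's measure on $X(K_v)$ and the measure on the fibers, up to constants whose product over $v$ is accounted for by the Tamagawa normalizations. As $\rho_v$ has integral $1$ on each fiber, the right-hand side is $2^{-r}\tau_H(X)$. The total is $2^{1-r}(1+r_0/3)\tau_H(X)$, and we apply Lemma~\ref{lem:alpha}.
\end{proof}

\begin{lemma}\label{lem:secondary}
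  The residue of $Z(s)$ at $s=\frac45$ is $\frac45c'_{X,H}$, where
  \begin{equation*}
    c'_{X,H}=\frac\kappa4\,\zeta_E\Big(\frac35\Big)\prod_v\omega_v',\qquad
    \omega_v'=\frac1{\zeta_{E,v}(3/5)}\int_{\Kb_v}\int_{E_v}\frac{\rho_v((u,1)k)}{H_v(u,1)^{4/5}}\ddd u\ddd k.
  \end{equation*}
  The product converges absolutely and is positive. In the setting of Theorem~\ref{thm:sharp}, this is the constant stated there.
\end{lemma}

\begin{proof}
  By \eqref{eq:cusp_integrals}, the residue is $\frac\kappa5\sum_\gamma c_\gamma(\frac45)\int_\Kb\Theta_0(k\gamma,\frac45)\ddd k$. This is $\frac\kappa5\zeta_E(\frac35)$ times an Euler product, whose factors at $v\in S$ are the $\omega'_v$. Its factor at $\pfr$ is $\zeta_{E,\pfr}(\frac35)^{-1}$ times the right-hand side in Lemma~\ref{lem:moebius}, for
  \begin{equation*}
    \Lc(f)=\int_{\Kb_\pfr}\int_{E_\pfr}f((u,1)k)\ddd u\ddd k.
  \end{equation*}
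  The function $g\mapsto\int_{E_\pfr}(gf)(u,1)\ddd u$ transforms on the left under $\Bb(K_\pfr)$ by $|a|_\pfr^{5s-5}$. At $s=\frac45$, this is the modulus character $|a|_\pfr^{-1}$, and so $\Lc$ is $G(K_\pfr)$-invariant. Hence the factor is $\zeta_{E,\pfr}(\frac35)^{-1}\Lc(\rho_\pfr f_0)=\omega'_\pfr$.

  All $\omega_v'$ are positive and finite. Without $\rho_\pfr$, the factor would be $\zeta_{E,\pfr}(\frac85)^{-1}$. A triple collision at $\infty$ removes $O(q^{-9/5})$, and one elsewhere removes $O(q^{-2})$. Thus $\omega'_\pfr=1+O(q^{-8/5})$.

  Now consider the setting of Theorem~\ref{thm:sharp}, where $S=\{\infty\}$. We have
  \begin{equation*}
    \int_{|u|_p>1}|u|_p^{-8/5}\ddd u=\frac{p-1}{p^{8/5}}\Big(1-\frac1{p^{3/5}}\Big)^{-1},
  \end{equation*}
  and $\pi_n(p)$ is the probability that no three of $n$ random residues modulo $p$ agree. Sorting by the number $k\le2$ of nonintegral $u_i$ gives the formula for $\omega_p'$.

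  The measure on $G(\RR)$ is $\kappa\,|a|^{-1}\mathrm da\ddd n\ddd k$, with $a\in\RR^\times$. We substitute $u_i=au_i'+n$, where $u_4'=1$ and $u_5'=0$. The Jacobian is $|a|^3$, and $H_\infty^{-4/5}$ contributes $|a|^{-4}$. By Lemma~\ref{lem:rho}, $\kappa\omega'_\infty=\int_{\RR^3}H_\infty(u',1)^{-4/5}\ddd u'$. The same substitution with $n=0$ shows that this integral is $2V_\infty$. Finally, $\zeta(\frac35)<0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeta}]
  The continuation and the growth follow from Proposition~\ref{prop:cusp} and \eqref{eq:remainder}. Note that if $r_0\ge1$, then $\zeta_E/\zeta_K$ is a product of $r-1$ Dedekind zeta functions. Lemmas~\ref{lem:leading} and~\ref{lem:secondary} describe the poles. The asymptotic formula follows by Mellin inversion, on moving the contour to $\sigma=\frac34+\eps$.
\end{proof}

\section{The sharp cutoff}\label{sec:sharp}

Until the proof of the Corollary, $X$ is split over $\QQ$, and $H$ is the symmetric height. We identify $\PP^1(\RR)$ with $\RR/\pi\ZZ$ via $\theta\mapsto(\cos\theta,\sin\theta)$. Then $\Phi_s=\rho_\infty\eta^{-s}$, where
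\begin{equation*}
  \eta(\theta)=\max_C\prod_{ij\in C}[ij],\qquad[ij]=|\sin(\theta_i-\theta_j)|.
\end{equation*}
We have $\eta\asymp1$ on the support of $\rho_\infty$.

We use three classical estimates \cite{Tit86}. Away from the pole, $\zeta(s)\ll\tau^{1/2+\eps}$ for $\sigma\ge0$, and $\zeta(s)\ll\tau^{1/6+\eps}$ for $\sigma\ge\frac12$. Moreover, $\int_0^T|\zeta(\frac12+it)|^2\ddd t\ll T^{1+\eps}$ for $T\ge1$.

\subsection{Restricting the archimedean weight}

\begin{lemma}\label{lem:star}
  If $\theta_1,\dots,\theta_5$ are distinct and in cyclic order, then $\eta=[13][35][52][24][41]$.
\end{lemma}

\begin{proof}
  We read indices modulo $5$. By Ptolemy's relation,
  \begin{equation*}
    \frac{[i,i+1]\,[i-1,i+2]}{[i-1,i+1]\,[i,i+2]}<1.
  \end{equation*}
  Divide the product for a cycle $C$ by the claimed maximum, and by this ratio for each side $\{i,i+1\}$ in $C$. The result is a Laurent monomial in the five diagonals $[i,i+2]$ of degree $0$ in each index. It equals $1$ because the diagonals form a cycle of odd length.
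\end{proof}

Let $\chi:\RR_{\ge0}\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For a large parameter $\Lambda$, we replace $\rho_\infty$ by
\begin{equation*}
  \rho_\Lambda=\rho_\infty\prod_{i<j}\chi(\Lambda[ij]).
\end{equation*}
Then $\Phi_s$ is smooth and vanishes near the diagonals. The identity \eqref{eq:representation} and the estimates of Section~\ref{sec:main} remain valid if each point $x$ is counted with weight $\int_{G(\RR)}\rho_\Lambda(xg)\ddd g$. Let $N_\Lambda(B)$ be the weighted counting function, and $c'_\Lambda$ the constant of Lemma~\ref{lem:secondary} formed with $\rho_\Lambda$. The implied constants below are independent of $\Lambda$.

For $x\in U(\QQ)$, the $m_C(x)$ are proportional to nonzero integers of size at most $H(x)$. Hence all $[ij]$ are $\gg1/H(x)$ at any point $xg$ in the support of $\rho_\infty$. Also, $|\sin\theta|^{-2/5}$ is square-integrable, so the region $[ij]\le2/\Lambda$ contributes $O(1/\Lambda)$ to $\omega'_\infty$. For a sufficiently large constant $C_0$, we conclude that
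\begin{equation}\label{eq:Lambda}
  N_\Lambda(B)=N_{U,H}(B)\quad\text{if }\Lambda\ge C_0B,\qquad c'_\Lambda=c'_{X,H}+O(\Lambda^{-1}).
\end{equation}

\subsection{An oscillatory integral}

Let $\frac12+\eps\le\sigma\le2$, and put $e_k(\theta)=e^{2ik\theta}$. For a distribution $f$ on $\RR/\pi\ZZ$ with Fourier coefficients $\widehat f(k)$, we define
\begin{equation*}
  \|f\|_*^2=\sum_{k\in\ZZ}|\widehat f(k)|^2\Big(1+\frac{|k|}\tau\Big)^{-1-\eps}.
\end{equation*}

\begin{lemma}\label{lem:trace}
  We have
  \begin{equation*}
    \langle\Phi_s,f_1\otimes\dots\otimes f_5\rangle\ll\Lambda^{2\eps}\tau^{-\frac54}\prod_{i=1}^5\|f_i\|_*.
  \end{equation*}
  If $f_j$ is a unit point mass, the left-hand side is $\ll\Lambda^{2\eps}\tau^{-1}\prod_{i\ne j}\|f_i\|_*$.
\end{lemma}

\begin{proof}
  By a partition of unity, we work near a fixed stable point. At most two disjoint pairs of its coordinates coincide; we call these pairs \emph{close}. Fixing the sign of $\theta_i-\theta_j$ for each close pair determines the cyclic order. By Lemma~\ref{lem:star}, after renumbering, it is enough to treat
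  \begin{equation*}
    \Psi(\theta)\prod_{ij\text{ close}}\chi_\Lambda(\theta_i-\theta_j),\qquad
    \Psi(\theta)=\rho(\theta)\prod_{i\bmod5}\phi(\theta_i-\theta_{i+1}).
  \end{equation*}
  Here $\rho$ is a fixed smooth function. The function $\phi(\theta)$ is $|\sin\theta|^{-s}$ times a fixed smooth function vanishing near $0$; this is possible since close pairs are sides, not diagonals, of the cyclic order. The function $\chi_\Lambda$ is a smooth one-sided cutoff with $\|\chi_\Lambda'\|_1\ll1$ and $\|\chi_\Lambda''\|_1\ll\Lambda$, so that
  \begin{equation}\label{eq:chi}
    \widehat\chi_\Lambda(n)\ll\Lambda^\eps(1+|n|)^{-1-\eps}.
  \end{equation}

  Let $\mathcal T$ be convolution with $\phi$. Since $(\log|\sin\theta|)''=-1/\sin^2\theta$, van der Corput's second derivative test gives $\widehat\phi(n)\ll\tau^{-1/2}$ for all $n$. Hence $\mathcal T$ has operator norm $\|\mathcal T\|\ll\tau^{-1/2}$. Its kernel is bounded, so for $F,F'\in L^2$ acting by multiplication, the Hilbert--Schmidt norm of $F\mathcal TF'$ is $\ll\|F\|_2\|F'\|_2$. If $|a|^2=|F|$ and $|b|^2=|F'|$, the Schatten $4$-norm thus satisfies
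  \begin{equation*}
    \|a\mathcal Tb\|_{S_4}^4=\tr\big((|F|\mathcal T|F'|\mathcal T^*)^2\big)\ll\tau^{-1}\|F\|_2^2\|F'\|_2^2.
  \end{equation*}
  Given $F_1,\dots,F_5\in L^2$, write $F_i=a_ib_i$ with $|a_i|=|b_i|$. Then
  \begin{equation*}
    \mathcal I=\int\prod_iF_i(\theta_i)\,\phi(\theta_i-\theta_{i+1})\ddd\theta
  \end{equation*}
  is the trace of the product of the five operators $a_i\mathcal Tb_{i+1}$. By H\"older's inequality for Schatten norms and $\|\cdot\|_{S_5}\le\|\cdot\|_{S_4}$, we get
  \begin{equation}\label{eq:cycle}
    \mathcal I\ll\tau^{-\frac54}\prod_i\|F_i\|_2.
  \end{equation}
  Alternatively, fix $\theta_1$. The remaining integral is a matrix coefficient of the operator $\mathcal T(F_3\mathcal TF_4)\mathcal T$, between $F_2$ and $F_5$ multiplied by bounded functions. Hence
  \begin{equation}\label{eq:path}
    \mathcal I\ll\tau^{-1}\|F_1\|_1\prod_{i\ge2}\|F_i\|_2,
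  \end{equation}
  and likewise for any other distinguished index.

  Put $\widetilde f=(1-\tau^{-2}\partial^2)^{-1}f$. Applying $\prod_i(1-\tau^{-2}\partial_i^2)$ to $\Psi$ only replaces $\rho$ by a function whose derivatives are bounded uniformly in $s$. Expanding this function in a Fourier series, we see that $\langle\Psi,\bigotimes f_i\rangle$ satisfies the bounds \eqref{eq:cycle} and \eqref{eq:path} with $F_i=\widetilde f_i$.

  Finally, we expand the $\chi_\Lambda$ in Fourier series. For a close pair, this replaces $f_i,f_j$ by $e_nf_i,e_{-n}f_j$. Separating the ranges $|n|\le|k|/2$ and $|n|>|k|/2$ shows that
  \begin{equation*}
    \sum_n(1+|n|)^{-1-\eps}\Big(1+\frac{|k+n|}\tau\Big)^{-4}\ll\Big(1+\frac{|k|}\tau\Big)^{-1-\eps}.
  \end{equation*}
  By \eqref{eq:chi}, it follows that $\sum_n|\widehat\chi_\Lambda(n)|\,\|\widetilde{e_{\pm n}f}\|_2^2\ll\Lambda^\eps\|f\|_*^2$. Cauchy--Schwarz now gives the first claim. The second one follows in the same way, because $\|\widetilde{e_nf}\|_1\ll1$ for a unit point mass $f$.
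\end{proof}

\begin{lemma}\label{lem:norms}
  The three parts of an Eisenstein series over $\QQ$ at height $y$ satisfy
  \begin{equation*}
    \|\Ac\|_*\ll\tau^{\frac12}y^\sigma,\qquad\|\Cc\|_*\ll|\zeta(2s-1)|\,y^{1-\sigma},\qquad\|\Nc\|_*\ll\tau^{\frac12+\eps}y^{\frac12-\sigma}.
  \end{equation*}
\end{lemma}

\begin{proof}
  The first bound is clear. For $\varphi=e_{\pm k}$ with $k\ge0$, Cauchy's beta integral shows that the integral in \eqref{eq:C} has absolute value
  \begin{equation*}
    \bigg|\frac{\sqrt\pi\,\Gamma(s-\frac12)}{\Gamma(s)}\prod_{j=0}^{k-1}\frac{j+1-s}{j+s}\bigg|\ll\tau^{-\frac12},
  \end{equation*}
  as each factor of the product has modulus at most $1$. This gives the second bound. For $\lambda\ge\tau$, we apply Lemma~\ref{lem:nonconstant} to trigonometric polynomials of degree at most $\lambda$. By duality, $\sum_{|k|\le\lambda}|\widehat\Nc(k)|^2\ll\lambda^{1+\eps/2}y^{1-2\sigma}$, which implies the third bound.
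\end{proof}

\subsection{Counting in a single configuration}

For a measure $\mu$ on $\RR_{>0}$, we write $\mu(B)=\mu((0,B])$ and call $\int u^{-s}\ddd\mu(u)$ its Mellin transform. The function $\Theta(h,s)$ is the Mellin transform of a positive measure $\mu_h$. Likewise, $\Theta^\cu(h,s)$ is the Mellin transform of a positive measure $\mu_h^\cu$, by \eqref{eq:C} and since $\zeta(2s-1)/\zeta(2s)$ has nonnegative Dirichlet coefficients.

For cuspidal $h$, we translate the cusp to $\infty$. We then replace $\mu_h$ and $\Theta(h,s)$ by their averages over the left translates of $h$ by $u\mapsto u+n$, for $n\in\Ab_\QQ/\QQ$. This does not change the integrals over $[G]$. These translations fix the $y_i$, $\Ac$, and $\Cc$, while $\Nc$ has mean zero. So the averaging removes all terms with exactly one factor $\Nc$.

\begin{prop}\label{prop:single}
  Let $\frac79<\sigma_0<\frac45$. For all $B>0$, we have
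  \begin{equation*}
    \mu_h(B)-\mu_h^\cu(B)=\Res_{s=1}\,(\Theta-\Theta^\cu)(h,s)\frac{B^s}s+O\big(\Lambda^{2\eps}B^{\sigma_0}M_{\sigma_0,2/3}(h)\big).
  \end{equation*}
\end{prop}

\begin{proof}
  We may assume that $\eps$ is small in terms of $\sigma_0$, and we omit the factor $\Lambda^{2\eps}$ from all bounds. Fix a set $J$ that meets each block at most once. Let $\mu,\mu^\cu$ and $D,D^\cu$ be the parts of $\mu_h,\mu_h^\cu$ and $\Theta,\Theta^\cu$ in which the factors $\Ac$ occur exactly at the indices in $J$. As $\Phi_s$ vanishes on the diagonals, we have
  \begin{equation*}
    D(s)=\Big\langle\Phi_s,\bigotimes_{i\in J}\Ac_i\otimes\bigotimes_{i\notin J}(\Cc_i+\Nc_i)\Big\rangle,
  \end{equation*}
  up to the averaging. Put
  \begin{equation*}
    \Pi=\prod_{i\notin J}y_i,\qquad V=\Pi\prod_{i\in J}y_i^{-1},\qquad R=\frac BV,\qquad y=\ym.
  \end{equation*}
  Then $B^\sigma m_{J,\sigma}=\Pi R^\sigma$.

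  Let $D_n$ be a term of $D$ with $n$ factors $\Nc$. For $\sigma\ge\frac12+\eps$ and $|s-1|\ge\eps$, Lemmas~\ref{lem:trace} and~\ref{lem:norms} give
  \begin{align}
    B^sD_n(s)&\ll\Pi R^\sigma\,\tau^{\frac54+O(\eps)}\,y^{-\frac n2},\label{eq:general}\\
    B^sD_n(s)&\ll\Pi R^\sigma\,\tau^{\frac n2-1+O(\eps)}\,|\zeta(2s-1)|^{4-n}\,y^{-\frac n2}\qquad\text{if }|J|=1,\label{eq:one_atom}\\
    B^sD^\cu(s)&\ll\Pi R^\sigma\,\tau^{-1}\qquad\text{if }\sigma=1+\eps.\label{eq:constant}
  \end{align}
  In the cuspidal case, $D-D^\cu$ consists of terms with $n\ge2$.

  We claim that the error term for $J$ is
  \begin{equation}\label{eq:target}
    \ll\Pi R^{\sigma_0}\cdot\begin{cases}
      1,&\text{$h$ not cuspidal,}\\
      y^{-\frac49+O(\eps)},&\text{$h$ cuspidal, $J=\emptyset$,}\\
      y^{-\frac34+O(\eps)},&\text{$h$ cuspidal, $|J|=1$.}
    \end{cases}
  \end{equation}
  This suffices. In the second case, we use that $m_{\emptyset,\sigma_0}\le m_{\{1\},\sigma_0}\,y^{1-2\sigma_0}$ and $2\sigma_0-1>\frac59$.

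  By \eqref{eq:repulsion} and \eqref{eq:C}, both measures are supported on numbers $\gg V$. If $R$ is sufficiently small, then $\mu(B)=\mu^\cu(B)=0$. The residue then satisfies \eqref{eq:target}, by \eqref{eq:general} on the circle $|s-1|=\eps$. So we assume $R\gg1$.

  Let $\omega\ge0$ be smooth, supported in $[-1,1]$, and of integral $1$. Put $\Omega(z)=\int e^{zu}\omega(u)\ddd u$, which decays rapidly in vertical strips. For $T\ge1$, define
  \begin{equation*}
    \mu_T(B)=\int\mu(Be^{u/T})\,\omega(u)\ddd u=\frac1{2\pi i}\int_{\sigma=1+\eps}D(s)\,\Omega\Big(\frac sT\Big)\frac{B^s}s\ddd s,
  \end{equation*}
  and define $\mu_T^\cu$ in the same way. By positivity, $\mu(B)$ lies between the two values $\mu_T(Be^{\pm1/T})$, and similarly for $\mu^\cu$. By \eqref{eq:constant},
  \begin{equation*}
    \mu_T^\cu(Be^{1/T})-\mu_T^\cu(Be^{-1/T})\ll\Pi R^{1+\eps}T^{-1+\eps}.
  \end{equation*}
  Up to this error, $\mu(B)-\mu^\cu(B)$ lies between the two values $(\mu_T-\mu_T^\cu)(Be^{\pm1/T})$. We evaluate them by moving the contour to the left, separately for each term of $D-D^\cu$. Replacing $e^{\pm s/T}\Omega(s/T)$ by $1$ in the residue at $s=1$ costs another $O(\Pi R^{1+\eps}/T)$.

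  In the following bounds, we omit a factor $\Pi(RT)^{O(\eps)}$. If $h$ is not cuspidal, we move to $\sigma=\frac12+\eps$. By \eqref{eq:general}, the total error is
  \begin{equation*}
    \ll RT^{-1}+R^{\frac12}T^{\frac54}\ll R^{\frac79}\qquad\text{for }T\asymp R^{\frac29}.
  \end{equation*}
  If $h$ is cuspidal and $J=\emptyset$, the same line gives
  \begin{equation*}
    \ll RT^{-1}+R^{\frac12}T^{\frac54}y^{-1}\ll R^{\frac79}y^{-\frac49}\qquad\text{for }T\asymp(Ry^2)^{\frac29}.
  \end{equation*}
  If $h$ is cuspidal and $|J|=1$, we use \eqref{eq:one_atom}. The terms with $n\ge3$ are moved to $\sigma=\frac12+\eps$. Those with $n=2$ are moved to $\sigma=\frac34$, where the mean square of $\zeta$ applies. The total error is
  \begin{equation*}
    \ll RT^{-1}+R^{\frac12}Ty^{-\frac32}+R^{\frac34}y^{-1}\ll R^{\frac34}y^{-\frac34}\qquad\text{for }T\asymp(Ry^3)^{\frac14}.
  \end{equation*}
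  This proves \eqref{eq:target}.
\end{proof}

\subsection{Completion of the proof}

\begin{lemma}\label{lem:patch}
  Let $0<\sigma_0<1$. Suppose that for every large $j$ there is a polynomial $P_j$ of degree at most $4$ such that $f(B)=BP_j(\log B)+O(B^{\sigma_0})$ for $2^{j-2}\le B\le2^j$, uniformly in $j$. Then $f(B)=BP(\log B)+O(B^{\sigma_0+\eps})$ as $B\to\infty$, for a single polynomial $P$ of degree at most $4$.
\end{lemma}

\begin{proof}
  The polynomial $P_{j+1}-P_j$ is $O(2^{-j(1-\sigma_0)})$ on $[(j-1)\log2,j\log2]$. Hence its coefficients are $O(j^42^{-j(1-\sigma_0)})$, and we can take $P=\lim_jP_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
  By \eqref{eq:representation} and the uniqueness of Mellin transforms,
  \begin{equation*}
    N_\Lambda(B)=\sum_{\gamma\in\Ds}\sum_nc_{\gamma,n}\int_{[G]}\mu_{g\gamma}\Big(\frac Bn\Big)\ddd g.
  \end{equation*}
  Let $N_\Lambda^\cu(B)$ be the same expression with $\mu^\cu_{g\gamma}$ in place of $\mu_{g\gamma}$. We insert Proposition~\ref{prop:single} into their difference. By \eqref{eq:c_gamma} and the absolute convergence in \eqref{eq:remainder} near $s=1$, the residues add up to $B$ times a polynomial in $\log B$ of degree at most $4$. Since $\frac23>3(1-\sigma_0)$, Proposition~\ref{prop:majorant} and \eqref{eq:c_gamma} show that the error terms add up to $O(\Lambda^{2\eps}B^{\sigma_0})$.

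  The Mellin transform of $\mathrm dN_\Lambda^\cu$ is $Z^\cu(s)$. By Proposition~\ref{prop:cusp}, away from its poles and uniformly in $\Lambda$, we have $Z^\cu(s)\ll\tau^{-1/6+O(\eps)}$ for $\frac34+\eps\le\sigma\le1+\eps_0$. So Perron's integral converges absolutely, and we may move it to $\sigma=\frac34+\eps$. This picks up the poles at $1$ and $\frac45$. Altogether,
  \begin{equation*}
    N_\Lambda(B)=BP_\Lambda(\log B)+c'_\Lambda B^{\frac45}+O(\Lambda^{2\eps}B^{\sigma_0})
  \end{equation*}
  for $B\ge1$, with a polynomial $P_\Lambda$ of degree at most $4$.

  For $2^{j-2}\le B\le2^j$, we choose $\Lambda=C_02^j$ and use \eqref{eq:Lambda}. Then we apply Lemma~\ref{lem:patch} to $N_{U,H}(B)-c'_{X,H}B^{4/5}$. As $\sigma_0$ can be arbitrarily close to $\frac79$, this gives the asymptotic formula. Its constants were computed in Lemmas~\ref{lem:leading} and~\ref{lem:secondary}.
\end{proof}

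\begin{proof}[Proof of the Corollary]
  For $T\ge1$, mollification gives a smooth metric whose height $H_T$ satisfies $|\log(H_T/H)|\le1/T$, with $k$-th derivatives $O(T^k)$. Choose $w_T:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ beyond $e^{1/T}$, with $k$-th derivatives $O(T^k)$. The estimates of Section~\ref{sec:main} depend polynomially on finitely many derivatives of the metric. Hence, for some constant $A\ge1$,
  \begin{equation*}
    S_T(B):=\sum_{x\in U(K)}w_T\Big(\frac{H_T(x)}B\Big)=BP_T(\log B)+O(T^AB^{\frac45}).
  \end{equation*}
  Moreover, $S_T(Be^{-2/T})\le N_{U,H}(B)\le S_T(Be^{2/T})$.

  Comparison with $S_1$ gives $S_T(B)\ll B(\log B)^4$ uniformly in $T$. Take $T=2^{j/(10A)}$. For $B\asymp2^j$, it follows that $P_T(\log B)\ll j^4$, and hence also $P_T'(\log B)\ll j^4$. Therefore, $N_{U,H}(B)=BP_T(\log B)+O(j^4B/T)$ in this range, and Lemma~\ref{lem:patch} gives the asymptotic formula. For its leading term, we use the same two inequalities with fixed $T$, apply Theorem~\ref{thm:zeta}, and let $T\to\infty$.

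  Finally, let $H$ be regular. If the error term were $o(B^{4/5})$, partial summation would give $(s-\frac45)Z(s)\to0$ as $s\downarrow\frac45$. This contradicts Lemma~\ref{lem:secondary} unless $\zeta_E(\frac35)=0$.
\end{proof}

\end{document}
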